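# Explicit semistable reduction for arbitrary covers of the projective line

Claude

*Autonomous unpublished manuscript*

## Abstract

For a tame cover $C\to\mathbb P^1$, a semistable model of $C$ is obtained by separating the branch points and normalizing. This fails for wild covers. For a cover of any degree and any monodromy, we construct a polynomial whose roots replace the branch locus. It is independent of the valuation, and its degree is polynomial in the degrees of an equation of $C$. We deduce an algorithm that finds the Berkovich skeleton of any curve, in any residue characteristic, in polynomially many algebraic operations. For curves over $\mathbb Q$, we compute the positive genera of the components of the stable reduction in polynomial time.

## 1. Introduction

### 1.1 Previous results

Let $p$ be the residue characteristic. Liu and Lorenzini [LL] showed that for a Galois cover of degree prime to $p$, a semistable model of the base that separates the branch points has semistable normalization after a finite extension. From this, Helminck [H1] obtained an algorithm for the skeleton of a tame Galois cover with solvable group. He left open the non-solvable case, the wild case, and the running time. He later treated all tame covers [H2].

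For wild covers, the explicit results known to us concern degree $p$:

- Lehr and Matignon [LM] treat $p$-cyclic covers with equidistant branch locus, using a "monodromy polynomial". Arzdorf and Wewers [AW] remove equidistance.
- Fiore–Yelton [FY] and Gehrunger–Pink [GP] treat hyperelliptic curves at $p=2$.
- Ossen [O] treats all covers of $\mathbb P^1$ of degree $p$.

In 2026, Schwegele, Stern and Wewers [SSW] listed two cases with practical cover-based methods: monodromy of order prime to $p$, and degree $p$. By a different method they handled plane quartics at $p=2$ with non-hyperelliptic reduction.

For a general cover, suitable models are known to exist, by work of Coleman, Liu, and Amini–Baker–Brugallé–Rabinoff (see [ABBR]). They are constrained by the different function [CTT]. These results do not give the models in terms of an equation. The general procedure coming from Deligne and Mumford adjoins the $\ell^{2g}$ points of $\mathrm{Jac}(C)[\ell]$, so it is exponential in the genus $g$.

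### 1.2 The construction

Let $K$ be an algebraically closed field, complete for a nontrivial non-archimedean absolute value, with valuation ring $K^\circ$ and residue field $k$. Both characteristics are arbitrary. For a discretely valued ground field, take its completed algebraic closure.

Let $f:C\to\mathbb P^1$ be a separable cover of degree $n\ge2$, with $C$ smooth, projective and connected. Write it as
$$F(t,y)=0,\qquad f=t,$$
where $F\in K[t,y]$ is irreducible and monic of degree $n$ in $y$. Put
$$\delta=\deg_tF,\qquad m=n\delta-1 .$$

Let $E=K(T)[w]/(F(T,w))$. Let $\eta(Z)\in E[[Z]]$ be the solution of $F(T+Z,\eta)=0$ with $\eta(0)=w$. A **Padé form** is a polynomial
$$\Phi=\sum_{0\le i<\delta,\ 0\le j<n}\phi_{ij}(T,w)\,Z^iy^j,$$
with $\phi_{ij}\in K[T,w]$ not all zero in $E$, such that
$$\Phi(T,w,Z,\eta(Z))\equiv0\pmod{Z^m}.\tag{1}$$
This is a system of $m$ linear equations in $m+1$ unknowns, so a Padé form exists.

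The ring
$$\mathcal R=K[T,w,Z,y]/(F(T,w),\,F(T+Z,y))$$
is free of rank $n^2$ over $K[T,Z]$. Write the characteristic polynomial of multiplication by $\Phi$ as
$$\chi(T,Z,Y)=\sum_{i,j}c_{ij}(T)\,Z^iY^j .$$
From now on, only indices with $c_{ij}\neq0$ are used. Define
$$\Pi(T)=T(T-1)\cdot\operatorname{disc}_yF(T,y)\cdot\prod_{i,j}c_{ij}(T).$$

Let $S\subset\mathbb P^1(K)$ be a finite set containing $\infty$ and the roots of $\Pi$. Let $\Gamma_S\subset\mathbb P^{1,\mathrm{an}}$ be the tree spanned by $S$. A **fork** is a point of $\Gamma_S$ of valence at least $3$.

Let $\xi$ be the point attached to a closed disc $B_\xi$ of radius $\rho>0$, and let $r_{ij}$ be the number of roots of $c_{ij}$ in $B_\xi$, with multiplicity. For $\sigma>0$, let $I(\xi,\sigma)$ be the set of indices $(i,j)$ that maximize
$$|c_{ij}|_\xi\,\rho^i\sigma^j.$$
A point $\xi\in\Gamma_S$ of valence $2$ is a **corner** if, for some $\sigma$, the points $(r_{ij}+i,\,j)$ with $(i,j)\in I(\xi,\sigma)$ are not collinear.

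Corners are easy to list. Along an open edge of $\Gamma_S$ with centre $s\in S$, each $r_{ij}$ is constant and $|c_{ij}|_\xi=|b_{ij}|\rho^{r_{ij}}$, where $b_{ij}$ is the coefficient of $(T-s)^{r_{ij}}$ in $c_{ij}$. A non-collinear triple of indices therefore determines $(\log\rho,\log\sigma)$ through an invertible $2\times2$ integer linear system. So each edge has at most one corner per triple, and all corners have type 2.

### 1.3 New results

**Theorem A.** *Let $V$ be a finite set of type 2 points of $\Gamma_S$ containing all forks and corners. Then $f^{-1}(V)$ is a semistable vertex set of $(C,f^{-1}(S))$, with skeleton $f^{-1}(\Gamma_S)$. In particular, the normalization in $K(C)$ of the model of $\mathbb P^1$ defined by $V$ is semistable.*

*One can choose $\Phi$ over the ring generated by the coefficients of $F$, independently of the valuation, so that*
$$\deg c_{ij}\le n^5\delta^3,\qquad \deg\Pi\le 2n^{10}\delta^4 .$$

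Thus for $F\in\mathbb Z[t,y]$ one polynomial $\Pi$ serves for all primes. Also, every component of the stable reduction lies over a disc with a centre of degree at most $n^5\delta^3$ over the field of coefficients. For a separable cover $C\to C'$ of another curve, compose with a separable map $C'\to\mathbb P^1$ and choose $S$ and $V$ suitable for both maps to $\mathbb P^1$.

**Theorem B.** *The minimal skeleton of $C$, with its genera and edge lengths, can be computed from $F$ in $(n\delta)^{O(1)}$ operations of the following kinds:*

- *field operations in $K$;*
- *comparing two absolute values;*
- *listing the roots of a univariate polynomial of degree $(n\delta)^{O(1)}$;*
- *computing a basis of $L(D)$ for an effective divisor $D$ on $C$ of degree $(n\delta)^{O(1)}$.*

The last operation does not involve the valuation and is standard [He].

**Theorem C.** *Let $F\in\mathbb Z[t,y]$ be absolutely irreducible and monic in $y$, and let $p$ be a prime. For each $h\geq1$, the number of components of geometric genus $h$ in a semistable reduction of $C$ over $\overline{\mathbb Q}_p$ can be computed deterministically, in time polynomial in $p$, $n$, $\delta$ and the bit length of the coefficients of $F$.*

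*Within the same bound one can compute the potential toric rank of $\mathrm{Jac}(C)$, and decide whether $C$ and $\mathrm{Jac}(C)$ have potentially good reduction.*

None of these results assumes tameness or solvability, and none uses a Galois closure. Theorem B counts algebraic operations rather than bit operations, since the splitting field of $\Pi$ may be very large. The exponents are not optimized, and we make no claim of practical speed.

The idea of expanding at a variable centre and taking zeros of coefficients comes from the degree $p$ literature [LM, AW, O]. The new ingredients are the Padé form and a rigidity lemma (Lemma 3). Over a disc containing no root of $\Pi$, the reduction of $\Phi$ must be algebraic over the field generated by the reduction of $Z$. We show that this forces the residue curve to be rational with a single point at infinity.

## 2. Standard facts

We use the theory of [BPR]. A semistable vertex set of a marked curve is a finite set of type 2 points whose complement consists of open discs and finitely many open annuli, with the marked points in distinct discs. Such sets correspond to semistable models. We include the rays to the marked points in the skeleton.

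A type 2 point $x\in C^{\mathrm{an}}$ is an absolute value $|\cdot|_x$ on $K(C)$ with value group $|K^\times|$. Its residue field is the function field of a smooth projective curve $C_x/k$, of genus $g(x)$. Tangent directions at $x$ correspond to points of $C_x(k)$. Almost all of them (that is, all but finitely many) lead into open discs that are components of $C^{\mathrm{an}}\setminus\{x\}$. We call these discs *attached at $x$*. A tilde denotes reduction.

**(F1)** Let $\Omega$ be a disc attached at $x$ in the direction $\bar P$. If $|h|_x=1$, then $\operatorname{ord}_{\bar P}\tilde h$ is the number of zeros minus the number of poles of $h$ in $\Omega$.

Now let $\Omega$ be a disc or annulus of a semistable decomposition. Suppose $h$ has no pole in $\Omega$ and $|h|\le1$ on its boundary. Then $|h|\le1$ on $\Omega$, and $h$ has constant residue on $\Omega$. This residue is the value of $\tilde h$ at each direction leading into $\Omega$.

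**(F2)** If $|h|_x\le1$, then $\deg\tilde h\le\deg h$.

Let $\xi$ be the point of the disc $|t-a|\le|\pi|$, and put $\tau=(t-a)/\pi$. For $x$ over $\xi$, the local degree $n_x=[\mathcal H(x):\mathcal H(\xi)]$ equals the degree of $\tilde\tau$ on $C_x$, and $\sum_xn_x=n$. The map on tangent directions is $\tilde\tau$.

**(F3)** ([ABBR, §4].) Every semistable vertex set of $(\mathbb P^1,S)$ is contained in one, say $V'$ with skeleton $\Gamma'$, such that $f^{-1}(V')$ is a semistable vertex set of $(C,f^{-1}(S))$ with skeleton $f^{-1}(\Gamma')$. The corresponding map of models is then finite [ABBR, §5].

**(F4)** ([BPR, §4].) A vertex of genus $0$ and valence $1$ or $2$ that is adjacent to another type 2 vertex can be removed from a semistable vertex set. This deletes its edge or merges its two edges.

Let $\Lambda\subset K(C)$ be the span of the $t^iy^j$ with $0\le i<\delta$ and $0\le j<n$. It has dimension $m+1$, and its elements have poles only over $t=\infty$. Since $\deg t=n$ and $\deg y=\delta$, they have degree at most
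$$d=(\delta-1)n+(n-1)\delta .$$
As $n+\delta>2$, we have
$$d<2m.\tag{2}$$
We also put $\gamma=(n-1)(\delta-1)$, so that $g=g(C)\le\gamma$.

## 3. The degree bounds

**Lemma 1.** *Cramer's rule gives a Padé form satisfying the last assertion of Theorem A.*

*Proof.* Give $T,Z$ weight $1$ and $w,y$ weight $\delta$. Then $F$ has weight at most $n\delta$, and $\Delta=F_y(T,w)$ has weight at most $\kappa=(n-1)\delta$. Write
$$F(T+Z,w+U)=\sum F_{ab}(T,w)Z^aU^b.$$
The polynomial $F_{ab}$ has weight at most $(n-b)\delta$. Substituting $Z=\Delta^2Z'$ and $\eta=w+\Delta\eta'$ gives
$$\eta'=-\sum_{(a,b)\neq(0,0),(0,1)}F_{ab}\,\Delta^{2a+b-2}Z'^a\eta'^b .$$
By induction on $l\ge1$, the coefficient of $Z'^l$ in $\eta'$ is represented by a polynomial in $T,w$ of weight at most $\delta+(2l-1)\kappa$.

For $0\le l<m$, multiply the equation of (1) belonging to $Z^l$ by $\Delta^{2l}$. Its coefficients become polynomials of weight at most $(2l+1)\kappa$. So all minors of the system have weight at most $m^2\kappa$. A nonzero minor of maximal size yields a nonzero solution whose entries are $0$ or signed minors. The resulting $\Phi$ has weight at most $m^2\kappa+m\le(n\delta)^3$.

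Reduction to the basis $w^ay^b$ $(a,b<n)$ of $\mathcal R$ does not increase weights. Hence $\deg c_{ij}\le n^2(n\delta)^3$.

The same argument with $T,w$ of weight $0$ gives $\deg_Z\chi\le n^2m$. So at most $n^2(n^2m+1)\le n^5\delta$ of the $c_{ij}$ are nonconstant. The discriminant has degree less than $2n\delta$, and the bound on $\deg\Pi$ follows. ∎

## 4. A rigidity lemma

In this section, curves are smooth, projective and connected over $k$. For a nonconstant map $u$, write $e_P(u)$ for its ramification index at $P$ and $\deg_iu$ for its inseparable degree. Both are multiplicative in towers. We have $e_P(u)\ge\deg_iu$, with equality for almost all $P$. Isomorphisms count as purely inseparable maps.

**Lemma 2.** *Let $\tau$ and $\phi$ be nonconstant functions on a curve $X$ that factor through $u:X\to X'$. Suppose that at some point $P$,*
$$e_P(\tau)=\deg_i\tau\qquad\text{and}\qquad\operatorname{ord}_P\phi>\tfrac12\deg\phi .$$
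*Then $u$ is purely inseparable.*

*Proof.* The first condition forces $e_P(u)=\deg_iu$. Writing $\phi=\phi_0\circ u$, the second gives
$$e_P(u)\deg\phi_0\ \ge\ \operatorname{ord}_P\phi\ >\ \tfrac12\deg u\,\deg\phi_0.$$
So the separable degree of $u$ is less than $2$. ∎

**Lemma 3.** *Let $\tau$ be a nonconstant function on a curve $X$, with pullbacks $\tau_1,\tau_2$ to $X\times X$. Let $\Psi\in k(X\times X)^\times$. Suppose that for almost all $P\in X(k)$, the function $\Psi_P=\Psi(P,\cdot)$ satisfies*
$$\operatorname{ord}_P\Psi_P>\tfrac12\deg\Psi_P.\tag{3}$$

*(a) If $\Psi$ is algebraic over $k(\tau_2-\tau_1)$, then $X$ has genus $0$ and $\tau^{-1}(\infty)$ is a single point.*

*(b) If $\Psi$ is algebraic over $k(\tau_2/\tau_1)$, then $X$ has genus $0$, and $\tau^{-1}(0)$ and $\tau^{-1}(\infty)$ are single points.*

*Proof.* Put $\theta=\tau_2-\tau_1$ in case (a), and $\theta=\tau_2/\tau_1$ in case (b). The field $k(\theta,\Psi)$ is the function field of a curve $X'$. So there are a rational map $u:X\times X\dashrightarrow X'$ and functions $\theta_0,\Psi_0$ on $X'$ with $\theta=\theta_0\circ u$ and $\Psi=\Psi_0\circ u$.

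For almost all $P$, restriction to $\{P\}\times X$ gives a map $u_P:X\to X'$ with
$$\Psi_0\circ u_P=\Psi_P,\qquad
\theta_0\circ u_P=\begin{cases}\tau-\tau(P)&\text{in (a)},\\ \tau/\tau(P)&\text{in (b)}.\end{cases}$$
By Lemma 2, $u_P$ is purely inseparable for almost all $P$. It is then bijective and preserves the genus. So it suffices to prove the conclusions for $(X',\theta_0)$.

The degree $q=\deg\tau/\deg\theta_0$ of $u_P$ does not depend on $P$. Hence neither does the subfield $u_P^*k(X')=k(X)^q$. For two such points $P,P'$, we obtain a $k$-automorphism $\alpha=(u_P^*)^{-1}u_{P'}^*$ of $k(X')$. It satisfies
$$\alpha(\theta_0)=\theta_0+\tau(P)-\tau(P')\ \text{ in (a)},\qquad
\alpha(\theta_0)=\frac{\tau(P)}{\tau(P')}\,\theta_0\ \text{ in (b)}.$$

Thus $X'$ has infinitely many automorphisms preserving a nonempty finite set, namely $\theta_0^{-1}(\infty)$ in (a) and $\theta_0^{-1}\{0,\infty\}$ in (b). In any characteristic, this forces $X'$ to have genus $0$ and the set to have at most two points. This proves (b).

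In (a), suppose $\theta_0$ has two poles. Then it is a Laurent polynomial in a coordinate $s$, and every $\alpha$ has the form $s\mapsto cs^{\pm1}$. Such a substitution preserves the constant term of $\theta_0$. This is a contradiction when $\tau(P)\ne\tau(P')$. ∎

## 5. Proof of Theorem A

### 5.1 Reducing the Padé form

Fix a type 2 point $x\in C^{\mathrm{an}}$. Every finite-dimensional subspace $U\subset K(C)$ has an *orthonormal* basis, meaning a basis of elements of absolute value $1$ with linearly independent residues.

Indeed, suppose $U\subset L(D)$ with $D\ge0$. Choose $\deg D+1$ points $Q_l$ in distinct discs attached at $x$ that avoid $D$. A nonzero $h\in U$ has no zero in at least one of these discs, so $|h|_x=\max_l|h(Q_l)|$ by (F1). Gaussian elimination on the evaluation vectors, always pivoting on a largest entry, gives the basis.

Let $\mathcal O\subset K(C)$ be the valuation ring of $x$. Give $K(C)\otimes_KK(C)$ the norm whose unit ball is $\mathcal O\otimes_{K^\circ}\mathcal O$. In a tensor product of orthonormal bases, this is the maximum norm. Its residue ring $k(C_x)\otimes_kk(C_x)$ is a domain, because $k$ is algebraically closed. So the norm is multiplicative.

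Embed $\mathcal R$ in $K(C)\otimes_K K(C)$ by
$$T\mapsto t\otimes1,\quad w\mapsto y\otimes1,\quad T+Z\mapsto1\otimes t,\quad y\mapsto1\otimes y.$$
Then $\Phi$ is a nonzero element of $K(C)\otimes\Lambda$. Let $\sigma$ be its norm, and choose $\lambda\in K$ with $|\lambda|=\sigma$. Let $\tilde\Phi\in k(C_x\times C_x)^\times$ be the residue of $\Phi/\lambda$.

**Lemma 4.** *The function $\tilde\Phi$ satisfies (3) on $X=C_x$.*

*Proof.* Write $\Phi/\lambda=\sum h_l\otimes v_l$, where $(v_l)$ is an orthonormal basis of $\Lambda$. The $h_l$ are polynomials in $t,y$ with $\max_l|h_l|_x=1$.

Almost every $\bar P\in C_x(k)$ has the following two properties:

- it leads into an attached disc containing no pole of $t$ and no zero of $F_y$;
- some $\tilde h_l(\bar P)$ is nonzero.

Choose $P\in C(K)$ in such a disc, and put $\phi=\sum h_l(P)v_l\in\Lambda$. By (F1), $|\phi|_x=1$ and $\tilde\phi=\tilde\Phi(\bar P,\cdot)$.

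The coefficients of $\eta$ are polynomials in $T$, $w$ and $1/F_y(T,w)$. So (1) specializes at $P$ and gives $\operatorname{ord}_P\phi\ge m$. Since $\phi$ has no pole in the disc, (F1) gives $\operatorname{ord}_{\bar P}\tilde\phi\ge m$. By (F2) and (2), $\deg\tilde\phi\le d<2m$. ∎

### 5.2 The local statement

**Proposition 5.** *Let $\xi$ be the type 2 point of the disc $|t-a|\le|\pi|$. Let $x$ lie over $\xi$, and put $\tau=(t-a)/\pi$.*

*(a) If $\xi\notin\Gamma_S$, then $g(x)=0$ and $\tilde\tau$ has exactly one pole on $C_x$.*

*(b) If $\xi\in\Gamma_S$ is neither a fork nor a corner, and $a\in S$, then $g(x)=0$ and $\tilde\tau$ has exactly one zero and one pole on $C_x$.*

*Zeros and poles are counted here without multiplicity.*

*Proof.* Let $\tau_1,\tau_2$ be the pullbacks of $\tilde\tau$ to $C_x\times C_x$. The residue of $Z/\pi$ is $z=\tau_2-\tau_1\neq0$. So $c_{ij}(T)Z^i\Phi^j$ has norm $|c_{ij}|_\xi|\pi|^i\sigma^j$.

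By Cayley–Hamilton, $\chi(T,Z,\Phi)=0$. Scaling this relation and reducing gives
$$\sum_{(i,j)\in I}\tilde c_{ij}(\tau_1)\,z^i\,\tilde\Phi^j=0,\qquad I=I(\xi,\sigma).\tag{4}$$
Here $\tilde c_{ij}$ is a nonzero polynomial over $k$. Its roots are the residues of $(s-a)/\pi$, where $s$ runs over the roots of $c_{ij}$ in $B_\xi$.

(a) Since $\infty\in S$ and $\xi\notin\Gamma_S$, the disc $B_\xi$ contains no point of $S$. All $\tilde c_{ij}$ are therefore nonzero constants, and (4) shows that $\tilde\Phi$ is algebraic over $k(z)$. Apply Lemmas 4 and 3(a).

(b) Since $\xi$ is not a fork, every $s\in S\cap B_\xi$ satisfies $|s-a|<|\pi|$. Hence $\tilde c_{ij}=\beta_{ij}\tau_1^{r_{ij}}$ with $\beta_{ij}\in k^\times$.

At least two values of $j$ occur in $I$, because $\tilde\Phi\ne0$ and $\tau_1,z$ are algebraically independent. Since $\xi$ is not a corner, there are then $A,\mu\in\mathbb Q$ with $r_{ij}+i=A-\mu j$ for all $(i,j)\in I$. After adjoining a root of $\tau_1$ and dividing by $\tau_1^A$, relation (4) becomes
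$$\sum_{(i,j)\in I}\beta_{ij}\Big(\frac{\tau_2}{\tau_1}-1\Big)^i\big(\tau_1^{-\mu}\tilde\Phi\big)^j=0 .$$
Choose an integer $b\ge1$ with $b\mu\in\mathbb Z$. Then $\Psi=\tau_1^{-b\mu}\tilde\Phi^b$ is algebraic over $k(\tau_2/\tau_1)$. It satisfies (3), since $\Psi_P$ is a nonzero constant multiple of $\tilde\Phi_P^{\,b}$ for almost all $P$. Apply Lemma 3(b). ∎

### 5.3 End of the proof

Since $0,1,\infty\in S$, the set $V$ is nonempty. It is a semistable vertex set of $(\mathbb P^1,S)$ with skeleton $\Gamma_S$. Choose $V'\supset V$ as in (F3), of minimal cardinality, with skeleton $\Gamma'$.

Suppose $\Gamma'\ne\Gamma_S$. Then $\Gamma'$ has a leaf $\xi\in V'$ outside $\Gamma_S$, and the only edge at $\xi$ points towards $\infty$. For $x$ over $\xi$, the edges of $f^{-1}(\Gamma')$ at $x$ correspond to the poles of $\tilde\tau$. By Proposition 5(a), every such $x$ has genus $0$ and valence $1$. By (F4) we can remove $\xi$ and all its preimages, which contradicts minimality.

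So $\Gamma'=\Gamma_S$. Suppose there is some $\xi\in V'\setminus V$. It is neither a fork nor a corner. By Proposition 5(b), every point over $\xi$ has genus $0$ and valence $2$. Again (F4) contradicts minimality.

Hence $V'=V$. Together with Lemma 1, this proves Theorem A. ∎

**Example.** The proof applies to any space $\Lambda$ of polynomial functions of degree at most $d$, and any form vanishing to order $m>d/2$. For $y^2=t^3+a_4t+a_6$ in characteristic $0$, one may take the tangent line
$$\Phi=2w(y-w)-(3T^2+a_4)Z,$$
with $m=2$ and $d=3$. Then
$$\chi(T,Z,0)=Z^4\big(\psi_3(T)+4(T^3+a_4T+a_6)Z\big)^2,$$
where $\psi_3=3T^4+6a_4T^2+12a_6T-a_4^2$ is the $3$-division polynomial. So the construction recovers the classical use of $3$-torsion at $p=2$.

## 6. Proof of Theorem B

Theorem A locates the skeleton over the tree. It remains to find the vertices and how they are joined. This replaces the "covering data" and "twisting data" of [H1]. We read both from ranks of matrices.

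**Step 1: the base.** Compute $\Phi$ as in Lemma 1, and then $\chi$ and $\Pi$. This is linear algebra of polynomial size over polynomial rings in a bounded number of variables. Let $S$ consist of $\infty$ and the roots of $\Pi$.

List the forks, which are the discs $|t-s|\le|s-s'|$ for distinct finite $s,s'\in S$. List the corners as in §1.2. Add the midpoint of each finite edge between these vertices, and call the resulting set $V$. It has polynomial size. Each radius is represented as $|\pi|$, where $\pi$ is found by extracting roots.

Let $\mathcal G$ be the skeleton of the unmarked curve $C$ with vertex set $f^{-1}(V)$. It has no loop edges, and all its valences are at most $n|V|$. Put
$$M=2\gamma+n|V|,\qquad N=nM+2n(\gamma+1)+1.$$

Call $a\in B_\xi$ **free** at $\xi\in V$ if its residue class $|t-a|<|\pi|$ contains no point of $S$. By Theorem A, the preimage of this class is a union of discs, each attached at a point over $\xi$. For $P\in f^{-1}(a)$, let $x(P)$ be the point at which the disc containing $P$ is attached. The fibre $f^{-1}(a)$ has $n$ distinct points. By (F1) and (F2), exactly $n_x$ of them have $x(P)=x$.

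For each $\xi\in V$, choose free points $a_{\xi,0},\dots,a_{\xi,N}$ in distinct residue classes. They can be found among the points $s+\omega\pi$, where $s\in S\cap B_\xi$ and $\omega^\ell=1$, for an integer $\ell>|S|+N$ invertible in $k$.

Let $\mathcal Q_\xi$ be the union of the fibres over $a_{\xi,1},\dots,a_{\xi,N}$, and put $\mathcal Q=\bigcup_\xi\mathcal Q_\xi$.

**Step 2: the vertices.** Let $P\in f^{-1}(a_{\xi,0})$. Put $x=x(P)$, and let $\Omega_P$ be the disc containing $P$. Choose a nonconstant $h\in L((\gamma+1)P)$. Translate and scale $h$ so that it vanishes at some point of $\mathcal Q_\xi$ and $\max_{\mathcal Q_\xi}|h|=1$.

By the maximum principle, $|h|\le|h|_x$ outside $\Omega_P$. The set $\mathcal Q_\xi$ meets more than $\gamma+1$ discs attached at $x$, and $h$ has no zero in at least one of them. Hence $|h|_x=1$.

The function $h$ has more poles than zeros in $\Omega_P$. So $\tilde h$ is nonconstant on $C_x$, of degree at most $\gamma+1$.

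On each component $\Omega\ne\Omega_P$ of $C^{\mathrm{an}}\setminus\{x\}$, the residue of $h$ is constant. Indeed, $h(\Omega)$ is connected, open in $\mathbb P^{1,\mathrm{an}}$, and contained in the closed unit disc. It therefore omits the Gauss point and lies in one residue class.

Call $c\in k$ *common* if, for every $1\le l\le N$, it is the residue of $h$ at some point over $a_{\xi,l}$. There are at most $n$ common values. Compute
$$\mathcal Q(P)=\{Q\in\mathcal Q_\xi:\ \text{the residue of }h(Q)\text{ is not common}\}.$$

Let $x'\ne x$ lie over $\xi$. The points $Q\in\mathcal Q_\xi$ with $x(Q)=x'$ all lie in one component $\Omega$, and they meet every fibre. Their residue is therefore common. So every $Q\in\mathcal Q(P)$ has $x(Q)=x$.

Conversely, $\tilde h$ takes common values at no more than $n(\gamma+1)$ points of $C_x$. So for all but $n(\gamma+1)$ indices $l$, the set $\mathcal Q(P)$ contains every $Q$ over $a_{\xi,l}$ with $x(Q)=x$. By the choice of $N$:

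- $x(P)=x(P')$ if and only if $\mathcal Q(P)\cap\mathcal Q(P')\neq\emptyset$;
- $\mathcal Q(P)$ meets more than $nM$ discs attached at $x(P)$.

This determines the vertices $x$ of $\mathcal G$ and the degrees $n_x$. For each $x$, fix one $P$ with $x(P)=x$, and put $\mathcal Q_x=\mathcal Q(P)$.

**Step 3: genera and edges.** Let $D=M\sum_{\xi\in V}f^*(a_{\xi,0})$. The part of $D$ lying in discs attached at $x$ reduces to a divisor $D_x$ on $C_x$ of degree $Mn_x$.

For a set $J$ of vertices, let $H(J)$ be the space of tuples in $\bigoplus_{x\in J}L(D_x)$ whose values agree at the two ends of each edge joining vertices of $J$. Let $\epsilon(J)$ be the number of such edges.

We have $\deg D_x-\operatorname{valence}(x)\geq2g(x)$. By Riemann–Roch, an element of $L(D_x)$ can take arbitrary prescribed values at the edge directions. Writing $H$ for the space belonging to all vertices, it follows that $H\to H(J)$ is surjective and
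$$\dim H(J)=\sum_{x\in J}\big(Mn_x+1-g(x)\big)-\epsilon(J).\tag{5}$$
The genus formula $g=b_1(\mathcal G)+\sum_x g(x)$ then gives $\dim H=\deg D+1-g$.

Let $v\in L(D)$ satisfy $\max_x|v|_x=1$. By (F1), its residues at the vertices form a nonzero element of $H$. A nonzero element of $L(D_x)$ has at most $nM$ zeros. Hence $\max_{Q\in\mathcal Q}|v(Q)|=1$. By scaling, these two maxima agree for every $v\in L(D)$.

By Gaussian elimination, compute a basis $(v_i)$ of $L(D)$ whose evaluation vectors on $\mathcal Q$ are integral and have linearly independent residues. The $v_i$ reduce to linearly independent elements of $H$. Since $\dim L(D)\ge\deg D+1-g$, they reduce to a basis of $H$.

Consider the matrix over $k$ of residues of the $v_i(Q)$. Let $R(J)$ be the rank of its columns indexed by $\bigcup_{x\in J}\mathcal Q_x$. Evaluation at these points is injective on $H(J)$, because $\mathcal Q_x$ meets more than $nM$ discs. Thus $R(J)=\dim H(J)$, and (5) gives
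$$g(x)=Mn_x+1-R(\{x\}),$$
$$\#\{\text{edges joining }x\text{ and }x'\}=R(\{x\})+R(\{x'\})-R(\{x,x'\})\qquad(x\ne x').$$
These ranks can be computed on lifts to $K^\circ$, since a residue is zero exactly when its lift has absolute value less than $1$.

**Step 4: lengths.** Every edge of $\mathcal G$ has an endpoint $x$ over a midpoint. By Proposition 5(b), the corresponding map of annuli has degree $n_x$. So the length of the edge is the length of its image divided by $n_x$ [BPR, §2].

Finally, remove superfluous vertices by (F4) to obtain the minimal skeleton. All sets, divisors and matrices above have size $(n\delta)^{O(1)}$. ∎

## 7. Proof of Theorem C

The algorithm of §6 uses many algebraic numbers at once. To bound bit complexity, we show that $g(x)$ and $n_x$ can be found from a single point. In this section $K=\mathbb C_p$, the set $S$ consists of $\infty$ and the roots of $\Pi$, and $V$ consists of the forks and corners.

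### 7.1 The residue curve from one point

Let $a$ be free at $\xi\in V$, and put $\tau=(t-a)/\pi$. Call $a$ **generic** if, for every $x$ over $\xi$, each zero of $\tilde\tau$ on $C_x$ has order $\deg_i\tilde\tau$. Apply Riemann–Hurwitz to the separable parts of the maps $\tilde\tau$. It shows that the non-generic points lie in at most
$$\sum_x\big(2g(x)+2n_x\big)\le2\gamma+2n$$
residue classes.

Let $P\in f^{-1}(a)$ and $x=x(P)$. Choose $0\ne\phi\in\Lambda$ with $\operatorname{ord}_P\phi\ge m$. Let $G(\tau,Y)$ be its characteristic polynomial over $K(\tau)$. The Newton polygon of $G$ for the Gauss norm gives the values $\sigma=|\phi|_{x'}$, for $x'$ over $\xi$.

For each such $\sigma$, choose $\lambda$ with $|\lambda|=\sigma$. Scale $G(\tau,\lambda Y)$ to have Gauss norm $1$, and let $G_\sigma\in k[\tau,Y]$ be its reduction.

**Lemma 6.** *Consider the pairs $(\sigma,H)$ where $H\ne Y$ is a monic irreducible factor of $G_\sigma$ in $k(\tau)[Y]$, of multiplicity $e$. The numbers*
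$$e\cdot\operatorname{ord}_{\tau=0}H(\tau,0)$$
*are nonnegative with sum at most $d$, and exactly one of them is at least $m$.*

*Suppose $a$ is generic. For that distinguished pair, $g(x)$ is the geometric genus of the curve $H=0$, and $n_x=q\deg_YH$, where $q$ is the largest power of $p$ with $q\le e$.*

*Proof.* Over $\mathcal H(\xi)$, the polynomial $G$ is the product of the characteristic polynomials of $\phi$ in the fields $\mathcal H(x')$. By (F2), each of these extensions has degree equal to its residue degree, so characteristic polynomials commute with reduction. Therefore
$$G_\sigma=c(\tau)\,Y^b\prod_{x':\,|\phi|_{x'}=\sigma}H_{x'}^{\,e_{x'}} .$$
Here $H_{x'}$ is the minimal polynomial over $k(\tau)$ of the residue $\tilde\phi$ of $\phi/\lambda$ at $x'$, and $e_{x'}=[k(C_{x'}):k(\tilde\tau,\tilde\phi)]$.

The number $z_{x'}=e_{x'}\operatorname{ord}_0H_{x'}(\tau,0)$ is the order at $0$ of the norm of $\tilde\phi$. By (F1), it counts the zeros of $\phi$ in the discs attached at $x'$ over the residue class of $a$. Hence
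$$z_{x'}\ge0,\qquad z_x\ge m,\qquad \sum_{x'} z_{x'}\le d<2m.$$
This proves the first assertion and identifies the distinguished pair as $(|\phi|_x,H_x)$. It also gives $e_x\le e<2e_x$.

Suppose $a$ is generic. Apply Lemma 2 to $\tilde\tau$ and $\tilde\phi$ at the direction of $P$. It shows that $k(C_x)$ is purely inseparable over $k(\tilde\tau,\tilde\phi)$. So these two fields have the same genus, and $e_x$ is a power of $p$. The inequality $e_x\le e<2e_x$ then forces $e_x=q$. ∎

By uniqueness, the distinguished factor $H$ is defined over any finite field containing the coefficients of $G_\sigma$. It can be found by factoring over that field, since all other factors together contribute at most $d-m<m$.

Let $N_h(\xi)$ be the number of points of genus $h$ over $\xi$. For any free $a$,
$$N_h(\xi)=\sum_{P\in f^{-1}(a),\ g(x(P))=h}\frac1{n_{x(P)}} .\tag{6}$$
Evaluate (6) using the formulas of Lemma 6, for $4\gamma+4n+1$ free points in distinct residue classes. More than half of these points are generic, so the majority answer is correct.

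By Theorem A, all points of positive genus lie over $V$. For $h\ge1$, the number of components of genus $h$ is therefore
$$\sum_{s\in S\setminus\{\infty\}}\ \ \sum_{\xi\in V,\ s\in B_\xi}\frac{N_h(\xi)}{|S\cap B_\xi|}.\tag{7}$$

### 7.2 Running time

The following tasks take deterministic time polynomial in $p$ and the input size:

- factoring over number fields, finding the primes above $p$, and computing their local degrees, valuations and residue maps [Le1, BL];
- factoring bivariate polynomials over finite fields of characteristic $p$ [Le2];
- computing the genus of a plane curve over a finite field or over $\mathbb Q$ [Ko, He].

The polynomials $\Phi$, $\chi$ and $\Pi$ come from determinants of polynomial size over $\mathbb Z$, in a bounded number of variables. They are computed in polynomial time.

We work in number fields with a chosen prime above $p$. Over the completion of such a field, the Galois orbits of the roots of a squarefree polynomial correspond to the primes above the chosen one in the algebra it defines. The size of an orbit is the relative local degree. The terms of (6), and the inner sums of (7), are constant on these orbits. So it suffices to treat one root per orbit and weight it by the orbit size.

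Each term is then computed in a tower of five simple extensions of $\mathbb Q$.

1. Adjoin a root $s$ of the squarefree part $\Pi_0$ of $\Pi$. The Newton polygons of $\Pi_0(s+T)$ and of the $c_{ij}(s+T)$ give all forks and corners $\xi$ with $s\in B_\xi$, and the numbers $|S\cap B_\xi|$.
2. Adjoin a rational power $\pi$ of $p$ representing the radius of $\xi$.
3. Adjoin a root of unity $\omega$ of polynomially bounded order prime to $p$. Choose the free points among the $s+\omega^i\pi$, testing freeness with the Newton polygon of $\Pi_0(a+T)$.
4. Adjoin a root of $F(a,y)$, which gives $P$. Compute $\phi$ and $G$ by linear algebra.
5. For one value of $\sigma$ at a time, adjoin a rational power $\lambda$ of $p$ with $|\lambda|=\sigma$. Factor $G_\sigma$, and apply Lemma 6.

A nonzero algebraic number of polynomial degree and bit size has a valuation whose numerator and denominator are polynomially bounded. The exponents in steps 2 and 5 are obtained from such valuations by linear systems of size at most $2$, with polynomially bounded integer coefficients. So their numerators and denominators are also polynomially bounded.

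Each of the five extensions therefore has polynomial degree and bit size. Since the length of the tower is bounded, so does the whole tower. There are polynomially many towers, so (7) is computed in polynomial time.

Finally, the potential toric rank of the Jacobian is $g-\sum_xg(x)$, and the Jacobian has potentially good reduction exactly when this rank is $0$. For $g\ge1$, the curve has potentially good reduction exactly when some $g(x)$ equals $g$. ∎
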